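\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\h}{{\mathcal H}}
\newcommand{\mm}{{\mathfrak M}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Thermal Ionization, Diffusion and Saha's Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-time behaviour of an atom with $n$ electrons in a thermal Bose field. The electrons are interacting fermions in $\R^3$, and the potentials may have Coulomb tails. The coupling is translation invariant and of arbitrary strength, and the temperature is an arbitrary positive number. The field must have a smooth, positive spectral density, as the massless field does once its quanta are given an arbitrarily small line width. We prove that the atom loses all its electrons and that these diffuse independently, with a finite and positive Green--Kubo constant $D$. The occupation of a $k$-electron bound state decays like $t^{-3k/2}$, and the prefactors obey Saha's ionization equation in the volume $(4\pi Dt)^{3/2}$. The proof combines a Poincar\'e inequality for the incoming and outgoing fields with Nash's method for heat kernels.
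\end{abstract}

\section{Introduction}

An isolated atom in a heat bath has no equilibrium state, because its electrons can gain unlimited entropy by leaving. Fr\"ohlich and Merkli [FM] made this precise for an idealized one-electron atom at small coupling: they showed that the coupled system has no normal invariant state. They left two questions open. How does the atom evolve in time? And is the motion of the freed electron diffusive? We answer both, in the limit of large times, for a class of many-electron models and without any expansion in the coupling.

The formal Hamiltonian is
\begin{equation}
H=\sum_{j=1}^n\big(-\tfrac12\Delta_j+v_1(x_j)+\varphi(x_j)\big)+\sum_{i<j}v_2(x_i-x_j)+H_f .
\label{H}
\end{equation}
Here $\varphi$ is a homogeneous Bose field with free Hamiltonian $H_f$, at inverse temperature $\beta$. All electrons see the same field, and the coupling is not cut off in space.

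Our {\it main result} is a local limit theorem. At a large time $t$ the state is locally proportional to the non-normalizable Gibbs weight $e^{-\beta H}$, and the factor of proportionality is the heat kernel of $n$ independent Brownian particles. In particular, if $P_k(t)$ is the occupation of a bound state of the $k$-electron ion, then
\begin{equation}
P_k(t)\sim\frac{n!}{(n-k)!}\ \frac{Z_k}{\big(\nu\,(4\pi Dt)^{3/2}\big)^k},\qquad t\to\infty .
\label{intro}
\end{equation}
The number $Z_k$ is the Gibbs weight of the bound state, and $\nu$ is the partition function per unit volume of one unbound electron. When $k-1$ electrons are bound, the density of the others around the ion is $n_e(t)=(n-k+1)(4\pi Dt)^{-3/2}$. Hence
\begin{equation}
\lim_{t\to\infty}\frac{n_e(t)P_{k-1}(t)}{P_k(t)}=\nu\,\frac{Z_{k-1}}{Z_k}.
\label{saha}
\end{equation}
This is {\it Saha's equation} [Sa], with weights dressed by the field. For vanishing coupling its right side reduces to $(2\pi\beta)^{-3/2}e^{-\beta I}$, where $I$ is the ionization energy. The decay in (\ref{intro}) is algebraic because a diffusing electron can return and recombine.

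{\it Earlier work.} The result of [FM] was extended to Schr\"odinger operators in [FMS] and [HS]. These papers treat one electron and a small, spatially localized coupling, and they give no rate. For Hamiltonian models at fixed small coupling, diffusion was proved in [DFP], [DF] and [DK]. The particle there is alone, moves on a lattice and feels no binding potential. It is either coupled to independent baths at each site, or is very heavy and has an internal degree of freedom. Diffusion in a weak-coupling scaling limit of the Anderson model is the subject of [ESY]. Rigorous derivations of Saha's equation concern the Coulomb gas in equilibrium [Fe], [MM]. At the level of classical diffusion equations, the $t^{-3/2}$ tail is familiar from geminate recombination [APH].

{\it Scope.} The spectral density of our field is a smooth function of momentum and frequency. The undamped massless field of [FM], whose spectral measure lives on the light cone, is a limit of our fields but is {\it not} covered. A non-relativistic electron can overtake undamped radiation, and we do not control this effect. Our electrons are spinless and the Coulomb singularity is smoothed. The constants in the error terms come from a compactness argument and are not explicit.

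{\it Sources of the method.} As in [JP1] and [FM], we use the fact that the free Liouvillian translates the field quanta along a line. Discarding the quanta that have left is the idea of Lax and Phillips [LP]. Jak\v si\'c and Pillet [JP2] used that structure to treat confined classical systems at arbitrary coupling. Asymptotic annihilation operators and localization in Fock space are standard in scattering theory [HK], [DG]. The passage from dissipation to decay follows Nash [Na]. The main new ingredient is Theorem \ref{poincare}. It says, quantitatively, that a state which exchanges no quanta with the field at infinity is in local equilibrium with a constant profile.

{\it Organization of the paper.} Section 2 contains the model and the results. In Section 3 we state the Poincar\'e inequality, and in Section 4 we deduce the results from it. Section 5 collects estimates on the dynamics and on the Gibbs weight. The Poincar\'e inequality is proved in Section 6, and three remaining propositions in Section 7.

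\section{The model and the main results}

\subsection{Definition of the model}

\subsubsection{The atom}
Let $d=3n$ and $X=(x_1,\dots,x_n)\in\R^d$. On the antisymmetric subspace $\h_p$ of $L^2(\R^d)$ we consider
$$H_p=-\tfrac12\Delta+V,\qquad V(X)=\sum_jv_1(x_j)+\sum_{i<j}v_2(x_i-x_j).$$
\begin{itemize}
\item[(A1)] The functions $v_1,v_2$ are real and smooth, and $v_2$ is even. For some $0<\mu\le1$ and all $\alpha$, $|\partial^\alpha v_i(x)|\le C_\alpha\av x^{-\mu}$.
\end{itemize}
This includes atoms and molecules with static nuclei and smeared charges. A function of $X$ is called {\it symmetric} if it is invariant under the permutations $\pi\in S_n$ of the electrons.

\subsubsection{The field}
The field is specified by a form factor $g(q,u)$, where $q\in\R^3$ is a momentum and $u\in\R$ a frequency. The coupling constant is included in $g$.
\begin{itemize}
\item[(A2)] $g$ is a strictly positive Schwartz function, radial in $q$, and $g(q,-u)=e^{-\beta u/2}g(q,u)$.
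\end{itemize}
Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\R^3\times\R)$, with vacuum $\Omega_f$ and number operator $N$. Put $\varphi(f)=a^*(f)+a(f)$ and
$$g_x=e^{-iq\cdot x}g,\qquad g_X=\sum_jg_{x_j},\qquad\wt g_X=e^{-\beta u/2}g_X .$$
The field at $(x,t)$ is $\varphi(e^{itu}g_x)$. Its spectral density in the vector $\Omega_f$ is $g^2$, and the last condition in (A2) is the KMS condition. Let $\mathfrak h_0$ be the real span of the vectors $e^{itu}g_x$. The operators $e^{i\varphi(f)}$, $f\in\mathfrak h_0$, generate the Araki--Woods factor $\mm_f$. Its commutant is $J_f\mm_fJ_f$, where $J_f$ is the second quantization of $f\mapsto\overline{f(-q,-u)}$; see [AW], [Ar].

{\it Example.} Let $\delta_\Gamma$ be the centred Gaussian density of width $\Gamma>0$, let $\lambda\ne0$, and set
$$g(q,u)^2=\lambda^2e^{-q^2/\Lambda^2}\,\frac{u}{1-e^{-\beta u}}\ \frac{\delta_\Gamma(u-|q|)+\delta_\Gamma(u+|q|)}{2(q^2+\Gamma^2)} .$$
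Then (A2) holds. As $\Gamma\to0$ one recovers the thermal massless scalar field with ultraviolet cutoff $\Lambda$. Fields with a continuum of frequencies at each momentum also occur in the friction models of [BD], [DFS].

\subsubsection{The $W^*$-dynamical system}
On $L^2(\R^d_X\times\R^d_Y;\mathcal F)$ we define the Liouvillian
\begin{equation}
L=H_p^X-H_p^Y+\dG(u)+\varphi(G),\qquad G=g_X-\wt g_Y .
\end{equation}
It is essentially selfadjoint by Nelson's commutator theorem, with comparison operator $1-\Delta_X-\Delta_Y+\dG(1+u^2)$. Let $\h$ be the subspace of functions antisymmetric in $X$ and in $Y$. The observables form the factor $\mm=\mathcal B(\h_p)\otimes1\otimes\mm_f$ on $\h$. With $(J\psi)(X,Y)=J_f\psi(Y,X)$ we have $\mm'=J\mm J$ and $Je^{itL}=e^{itL}J$. We write
$$\sigma_t(A)=e^{itL}Ae^{-itL},\qquad\wt A=JA^*J .$$
By Trotter's formula $\sigma_t$ preserves $\mm$. This is the construction of [FM], applied to (\ref{H}).

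\subsubsection{The Gibbs weight and local states}
Let $dW_{X,Y}$ be the conditional Wiener measure on paths $b:[0,\beta/2]\to\R^d$ from $X$ to $Y$; its total mass is the heat kernel. With $f_b=\int_0^{\beta/2}e^{-\tau u}g_{b_\tau}d\tau$, define
\begin{equation}
\Omega^0(X,Y)=\int dW_{X,Y}(b)\exp\Big\{-\!\int_0^{\beta/2}\!\!V(b_\tau)d\tau+\iint_{\tau<\tau'}\!\ip{g_{b_\tau}}{e^{-(\tau'-\tau)u}g_{b_{\tau'}}}d\tau d\tau'\Big\}e^{-a^*(f_b)}\Omega_f .
\label{FK}
\end{equation}
Let $\Omega(X,Y)=\frac1{n!}\sum_\pi{\rm sgn}(\pi)\,\Omega^0(X,\pi Y)$. This function represents $e^{-\beta H/2}$. It is square integrable only locally.

Let $w_z(X)$ be the function $1+\min_\pi|X-\pi z|$, smoothed with a fixed radial mollifier. An observable is {\it localized at} $z\in\R^d$ if it is a finite sum of operators $K\otimes1\otimes e^{i\varphi(f)}$ of the following kind: $f\in\mathfrak h_0$, the operator $K$ on $L^2(\R^d)$ commutes with permutations, and for every $k$ the operator $w_z^kKw_z^k$ and its adjoint are bounded on all Sobolev spaces $H^j(\R^d)$, $j\ge0$. These {\it local observables} form a $*$-algebra which does not depend on $z$, but the bounds do depend on $z$. An estimate is called {\it uniform} if it depends on the observable only through these bounds and the list of vectors $f$.

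For local $A$ we put
$$Z(A)=Z_n(A)=\ip\Omega{A\Omega}.$$
Formally this is ${\rm tr}(e^{-\beta H}A)/{\rm tr}\,e^{-\beta H_f}$. A {\it local state} is a state $\omega$ on $\mm$ given by a unit vector $JQ\Omega$, with $Q$ local. Its formal density matrix is $e^{-\beta H/2}Q^*Qe^{-\beta H/2}$. For example, a multiple of a bound state projection of $H_p$ gives that bound state, dressed by the thermal field. The vectors $JQ\Omega$ are dense in $\h$ (Proposition \ref{iota}).

Finally, we use the system with $n=1$ and $V=0$ to define
\begin{equation}
\nu=\int\|\Omega(x,0)\|^2dx,\qquad c(t)=-\frac1\nu\int\ip{(e^{itL}\partial_{x^1}\Omega)(x,0)}{(\partial_{y^1}\Omega)(x,0)}\,dx .
\label{c}
\end{equation}
The function $c$ is the equilibrium velocity autocorrelation of an unbound electron, at the complex time $t+i\beta/2$.

\subsection{Results}

We assume (A1) and (A2) throughout. There is no further condition on $n$, $\beta$ or the size of $g$.

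\begin{theorem}[Local limit theorem]\label{llt}
The function $c(t)$ decays faster than any power, and $D=\int_0^\infty c(t)\,dt$ is strictly positive. There is an $\varepsilon>0$ such that, for every local state $\omega$ and every observable $A\ge0$ localized at $z$,
\begin{equation}
\omega(\sigma_t(A))=\frac{n!}{\nu^n}\,Z(A)\,\frac{e^{-|z|^2/4Dt}}{(4\pi Dt)^{3n/2}}+O(t^{-3n/2-\varepsilon}),\qquad t\to\infty,
\end{equation}
uniformly in $A$ and $z$.
\end{theorem}

\begin{theorem}[Saha's law]\label{sahathm}
Let $1\le k\le n$, and let $K\ge0$ be a non-zero local observable of the $k$-electron system which acts only on the electrons. Then $Z_k(K)>0$, and for some $\varepsilon>0$ and every local state $\omega$,
$$\omega\Big(\sigma_t\Big(\sum_{i_1<\dots<i_k}K_{i_1\dots i_k}\Big)\Big)=\frac{n!}{(n-k)!}\ \frac{Z_k(K)}{\big(\nu(4\pi Dt)^{3/2}\big)^k}\,\big(1+O(t^{-\varepsilon})\big).$$
\end{theorem}

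\begin{theorem}[Diffusion and complete ionization]\label{diff}
\
\begin{itemize}
\item[(a)] For every normal state $\omega$ and every bounded, continuous, symmetric $F$,
$$\lim_{t\to\infty}\omega\big(\sigma_t(F(X/\sqrt t))\big)=(4\pi D)^{-3n/2}\int F(X)\,e^{-|X|^2/4D}dX .$$
\item[(b)] In local states, $\omega(\sigma_t(|X|^2))=6nDt\,(1+O(t^{-\varepsilon}))$ for some $\varepsilon>0$.
\item[(c)] The spectrum of $L$ on $\h$ is purely absolutely continuous.
\end{itemize}
\end{theorem}

{\it Remarks.} 1) Discrete eigenfunctions of the $k$-electron Hamiltonian are Schwartz functions. Taking for $K$ the projection onto one of them gives (\ref{intro}).

2) By the case $k=1$, in a local state the expected total time that the electrons spend in a bounded region is finite.

3) Part (a) excludes normal invariant states and part (c) excludes eigenvalues of $L$. These are the two conclusions of [FM], now for the present model.

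\section{A Poincar\'e inequality for the asymptotic fields}

\subsection{Norms and local equilibrium}

Let $P=(P_X,P_Y)=-i(\nabla_X,\nabla_Y)$. For a function $r(X,Y)\ge0$ with Lipschitz constant at most $3$, set
$$\|\psi\|_{j,r}=\|r^j\psi\|+\|\av P^j\psi\|+\|(N+1)^{j/2}\psi\| .$$
We write $\|\psi\|_j=\|\psi\|_{j,\delta}$, where $\delta(X,Y)=\min_\pi|X-\pi Y|$. Let $\sS$ be the space of all $\psi$ with $\|w_0^k\psi\|_j<\infty$ for all $j$ and $k$. Let $\sT$ be the space of all $\psi$ such that, for some $k$, $\|w_0^{-k}\psi\|_j<\infty$ for all $j$. Both spaces are $J$-invariant, and the inner product extends to $\sS\times\sT$.

An operator is {\it tame} if it is bounded in each norm $\|\cdot\|_{j,r}$, $j\in\mathbb N$, uniformly in $r$. We allow operators with values in a tensor product with an auxiliary Hilbert space.

\begin{proposition}\label{tame}
(a) $\|e^{itL}\psi\|_{j,r}\le C_j\av t^{3j}\|\psi\|_{j,r}$ and
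$$\|(N+1)^{1/2}e^{itL}\psi\|_{j,r}\le C_j\av t^{3j+1}\|(N+1)^{1/2}\psi\|_{j,r}.$$
(b) A tame operator $B$ acts on $\sS$ and on $\sT$. For $k\in\mathbb Z$, and uniformly in $z$,
$$\|w_z^kB\psi\|_j\lesssim\|w_z^k\psi\|_{j+|k|+d+1}.$$
For $B=e^{itL}$ the constant grows polynomially in $t$.
\end{proposition}

Let $s$ be the variable conjugate to $u$, so that $(e^{itu}f)(s)=f(s+t)$. Time reversal $\Theta$ is complex conjugation combined with $q\to-q$. It commutes with $L$, preserves local observables, and reverses $s$. We put
$$\nu_n=\frac{\nu^n}{n!},\qquad W(X)=\sum_j\av{x_j}^{-\mu}+\sum_{i<j}\av{x_i-x_j}^{-\mu}.$$
For the system with $n=1$, $V=0$ we take $W=0$ instead. Let $\chi_z$ be the symmetrization of the standard Gaussian density centred at $z$.

\begin{proposition}\label{omega}
(a) $\|(1+\dG(u^2+s^2))^k\partial_{X,Y}^\alpha\Omega^0(X,Y)\|\le C_{k,\alpha}e^{-|X-Y|^2/2\beta}$. In particular $\Omega\in\sT$.

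(b) $J\Omega=\Theta\Omega=e^{itL}\Omega=\Omega$.

(c) $\inf_zZ(\chi_z)>0$, and $\rho_\beta(X):=\int\|\Omega(X,Y)\|^2dY=\nu_n+O(W(X))$.
\end{proposition}

Both propositions are proved in Section 5. We shall use the following elementary facts, in which $k_0=d+2$ and $m=m(X)$ is symmetric:
\begin{equation}
\int\|w_z^{-k_0}\psi\|_j^2\,dz\asymp\|\psi\|_j^2,\qquad\int\|w_z^{-k_0}(m-m(z))\Omega\|_j^2\,dz\lesssim\|\nabla m\|_{H^j}^2 .
\label{cells}
\end{equation}
The second follows from Proposition \ref{omega}(a) and $\|m(\cdot+y)-m\|\le|y|\,\|\nabla m\|$.

If $A$ is local, or is multiplication by a symmetric function in $L^2(\R^d)$, we set
\begin{equation}
\iota(A)=\big(2\cosh(\beta L/4)\big)^{-1}(A+\wt A)\Omega .
\label{defiota}
\end{equation}
We regard the annihilation operator as a map $a:\h\to\h\otimes\mathfrak h$, so that $\|1_Ia\psi\|^2=\ip\psi{\dG(1_I)\psi}$ for a set $I$ of values of $s$.

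\begin{proposition}\label{iota}
(a) For local $A$, $\iota(A)=e^{-\beta L/4}A\Omega=e^{\beta L/4}\wt A\Omega$. The vectors $A\Omega$, with $A\ge0$ local, span a dense subspace, and $A\Omega\ne0$ if $A\ne0$.

(b) Let $A$ be localized at $z$, and let $\psi=\iota(A)$ or $L\iota(A)$. Then $\|w_z^k\psi\|_j\lesssim1$ and $\|1_{|s|>R}\,a\psi\|\lesssim R^{-k}$ for all $j,k$, uniformly.

(c) For symmetric functions $f$ we have $\|\iota(f)\|\lesssim\|f\|$, $\|1_{|s|>R}\,a\iota(f)\|\lesssim R^{-k}\|f\|$ for all $k$, and $\|L\iota(f)\|+\|\iota(f)-f\Omega\|\lesssim\|\nabla f\|_{H^1}$.
\end{proposition}

The proof is given in Section 7. For $\psi\in\h$ we define its {\it profile}, and its distance from local equilibrium with constant profile, by
\begin{equation}
m_\psi(z)=\frac{\ip{\iota(\chi_z)}\psi}{Z(\chi_z)},\qquad[\psi]=\|\psi-m_\psi\Omega\|+\|\nabla m_\psi\|_{H^1}.
\end{equation}
The profile is a symmetric function, $m_\Omega=1$, and $\|m_\psi\|_{H^j}+[\psi]\lesssim\|\psi\|$.

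\subsection{The inequality}

Let $a(s)$ and $G(s)$ be the components of $a$ and of multiplication by $G$ at a given $s$. They take values in $\h\otimes L^2(\R^3)$. The operator $G(s)$ is tame, with bounds that decay rapidly in $s$. From $[a,L]=ua+G$ we get the pull-through formula
\begin{equation}
e^{itL}a(s+t)e^{-itL}=a(s)-i\int_0^te^{it'L}G(s+t')e^{-it'L}dt' .
\label{pull}
\end{equation}
Let $a^\pm(s)$ be the limits of the right side as $t\to\pm\infty$. Their difference is the radiated field,
$$S(s)=i\big(a^+(s)-a^-(s)\big)=\int_\R e^{itL}G(s+t)e^{-itL}dt .$$
We define an operator with values in $\h\otimes(\mathfrak h\oplus\mathfrak h)$ by
\begin{equation}
\DD\psi=\big(1_{s>0}\,a^+\psi+1_{s<0}\,a^-\psi,\ \ e^{-s^2}S\psi\big).
\end{equation}
By Proposition \ref{tame}, $\DD-(a,0)$ is tame. Applied to $\Omega$, the left side of (\ref{pull}) is $e^{itL}a(s+t)\Omega$. This tends to zero in $\sT$, since $a(s+t)\Omega$ decays rapidly while $e^{itL}$ grows polynomially. Hence $\DD\Omega=0$.

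\begin{theorem}[Poincar\'e inequality]\label{poincare}
There is a $j_0$ such that $[\psi]\lesssim\|\DD\psi\|_{j_0}$ for every $\psi\in\h$ all of whose norms $\|\psi\|_j$ are finite.
\end{theorem}

\section{Proof of the main results}

\subsection{Strategy of the proof}

By Proposition \ref{iota}(a), for selfadjoint local observables $A$ and $A'$,
\begin{equation}
\ip{\iota(A)}{e^{-itL}\iota(A')}=\ip{\sigma_t(A)\Omega}{\wt{A'}\Omega}.
\label{corr}
\end{equation}
For $A'=Q^*Q$ this equals $\omega(\sigma_t(A))$, where $\omega$ is the local state defined by $Q$.

We remove from $e^{-itL}\iota(A')$ the components that contain outgoing quanta. The norm of what remains decreases, and Theorem \ref{poincare} bounds the loss from below by the gradient of the profile. The profile is essentially a probability density, so Nash's argument gives decay. We then show that the profile solves the heat equation approximately in $L^2$. To finish, we split the time in (\ref{corr}) in two and take the inner product of two such profiles.

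Let $T$ be large and $R=T^\gamma$, where $\gamma>0$ is small and is chosen at the end. A quantity is {\it negligible} if it is $O(T^{-M})$ for every $M$. We write $F_1\preceq F_2$ if there is an exponent $C$, {\it independent of $\gamma$}, such that
$$F_1\le C_M\,(R^CF_2+T^{-M})\quad\text{for every }M.$$
Multiplicative constants may depend on $\gamma$.

A $T$-dependent vector $\xi$ is {\it regular} if $\|\xi\|_{j,0}\le C_jT^{C'}R^j$ for all $j$, with $C'$ independent of $j$. Splitting at $|P|,N^{1/2}\le R^2$ shows that a regular vector satisfies
\begin{equation}
\|\xi\|_{j,r}\lesssim R^{2j}\|\xi\|+\text{negligible},\qquad\text{if }r\lesssim R^2\text{ on the support of }\xi .
\label{reg}
\end{equation}

\subsection{The truncated evolution}

We consider two kinds of initial vectors $\psi$. The first is $\iota(A)$, with $A$ localized at $z$. The second is $L\iota(f)$, where $f$ is smooth and symmetric, and the diameter of its support modulo permutations and all its derivatives are $O(T^{C'})$ for some $C'$. For $0\le t\le2T$ put
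$$\psi_t=e^{-itL}\psi,\qquad\Gamma_\pm=\Gamma\big(e^{-(\pm s-R)_+}\big),\qquad\eta_t=\Gamma_+\psi_t,\qquad m_t=m_{\eta_t},\qquad N_R=\dG(1_{s>R}),$$
where $\Gamma(\cdot)$ is second quantization. All estimates below are uniform in $A$ and $z$.

\begin{proposition}\label{apriori}
The vector $1_{s<-R}\,a\psi_t$ is negligible, and $\eta_t$ is regular.
\end{proposition}

The proof is given in Section 7. By time reversal, every statement about $\Gamma_+e^{-itL}\psi$ has a counterpart for $\Gamma_-e^{itL}\psi$. Since $\|(1-\Gamma_\pm)\xi\|\le\|1_{\pm s>R}\,a\xi\|$, two initial vectors $\psi,\psi'$ satisfy
\begin{equation}
\ip{\psi'}{e^{-i(t+t')L}\psi}=\ip{\Gamma_-e^{it'L}\psi'}{\Gamma_+e^{-itL}\psi}+\text{negligible},\qquad0\le t,t'\le2T.
\label{split}
\end{equation}
The commutator $[\Gamma_+,\varphi(G)]$ involves only $1_{s>R}G$, which is negligible. Therefore, up to negligible terms,
\begin{equation}
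\partial_t\eta_t=-iL\eta_t-N_R\eta_t,\qquad\partial_t\|\eta_t\|^2=-2\|N_R^{1/2}\eta_t\|^2 .
\label{eta}
\end{equation}

\begin{proposition}\label{window}
Let $\theta(X)$ be symmetric and bounded with all its derivatives, and let $\xi_t=\theta\eta_t$. For $3R\le t\le2T-3R$,
$$[\xi_t]^2\preceq\int_{t-3R}^{t+3R}\big(\|N_R^{1/2}\xi_{t'}\|^2+\|[L,\theta]\eta_{t'}\|^2\big)\,dt' .$$
\end{proposition}

\begin{proof}
Call the right side $I^2$. We first show that $\|\DD\xi_t\|\preceq I$. By (\ref{eta}), Duhamel's formula and (\ref{reg}),
$$\|(N+1)^{1/2}(e^{-it'L}\xi_t-\xi_{t+t'})\|\preceq I,\qquad|t'|\le3R .$$
For $2R\le t'\le3R$, formula (\ref{pull}) gives, up to negligible terms,
$$\|1_{s>-R}\,a^+\xi_t\|\le\|1_{s>R}\,ae^{-it'L}\xi_t\|,\qquad\|1_{s<R}\,a^-\xi_t\|\le\|1_{s<-R}\,ae^{it'L}\xi_t\| .$$
Replace $e^{\mp it'L}\xi_t$ by $\xi_{t\pm t'}$, average over $t'$, and use Proposition \ref{apriori}. Both left sides are then $\preceq I$. This controls the first component of $\DD\xi_t$, and the second on $|s|<R$. On $|s|>R$ the factor $e^{-s^2}$ makes the second component negligible.

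Next we remove the region where $\delta$ is large. Write $\xi=\xi_t$ and $r=\min(\delta,R^2)$. Proposition \ref{coercive} below gives $\|\xi\|_{j,r}\lesssim\|\DD\xi\|_{j+3,r}+\|\xi\|$. Since $\DD\xi$ is regular, it follows that
$$\|1_{\delta>R^2}\,\xi\|\le C_j\big(R^6\|\DD\xi\|+R^{-2j}\|\xi\|\big)+\text{negligible}$$
for every $j$. Thus $\|1_{\delta>R^2}\,\xi\|\preceq I$.

Use a smooth, permutation invariant cutoff to write $\xi=\xi'+\xi''$, with $\xi'$ supported in $\delta\le2R^2$ and $\xi''$ in $\delta>R^2$. Both pieces are regular, so $[\xi'']+\|\DD\xi''\|\preceq I$. For $r=\min(\delta,2R^2)$ we have $\|\xi'\|_j=\|\xi'\|_{j,r}$, and hence $\|\DD\xi'\|_j\lesssim T^{C''}R^{2j}$ for all $j$. Splitting at $|P|,N^{1/2},\delta\le R^3$ yields $\|\DD\xi'\|_{j_0}\preceq\|\DD\xi'\|\preceq I$. Theorem \ref{poincare} now gives $[\xi']\preceq I$.
\end{proof}

\subsection{Decay and localization}

Let $E(t)=\|\eta_t\|^2$. By (\ref{eta}) and Proposition \ref{window} with $\theta=1$,
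\begin{equation}
[\eta_t]^2\preceq|E(t-3R)-E(t+3R)| .
\label{diss}
\end{equation}
Up to negligible errors, $E$ is non-increasing. Suppose that, with $b\ge1$ and again up to negligible errors,
$$E(t)\le\alpha+b\,\big(E(t-3R)-E(t+3R)\big)\qquad\text{for }3R\le t\le t_1 .$$
Then $E-\alpha$ contracts by a factor $b/(1+b)$ in each time step $6R$. Consequently
\begin{equation}
E(t_1)\le\alpha+\text{negligible},\qquad\text{provided }t_1\ge R^2b .
\label{rec}
\end{equation}
Since $E(t)\lesssim\|m_t\|^2+[\eta_t]^2$, there is an exponent $C_0$ such that
\begin{equation}
\|\eta_\tau\|\lesssim\sup_{t\le\tau}\|m_t\|+\text{negligible},\qquad R^{C_0}\le\tau\le T .
\label{relax}
\end{equation}

Now let $\psi=\iota(A)$, where $A\ge0$ is localized at $z$. By (\ref{corr}), the formula $\rho_t(f)=\ip{\iota(\bar f)}{\psi_t}$, for symmetric $f$, defines a positive symmetric measure of mass $Z(A)$. For $A=Q^*Q$ it is the distribution of the positions at time $t$.

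\begin{proposition}\label{nash}
There are exponents $C_1,C_2$ such that the following holds for $R^2\le t_1\le T$.

(a) $\|\eta_{t_1}\|^2+\int_{t_1}^T[\eta_t]^2dt\lesssim R^{C_1}t_1^{-d/2}$.

(b) Let $\ell=t_1^{1/2}R^{C_2}$ and $t\le t_1$. Then $\|1_{w_z>2\ell}\,m_t\|_{L^2}$ and $\rho_t(w_z^k1_{w_z>3\ell})$ are negligible, for every $k$. The same is true of $\|1_{w_z>2\ell}\nabla m_t\|_{L^2}$.
\end{proposition}

\begin{proof}
(a) By Proposition \ref{iota}(c), $m_t(y)$ differs from $\rho_t(\chi_y)/Z(\chi_y)$ by a function that is negligible in $L^2(dy)$. The latter quotient is bounded in $L^1(dy)$. Splitting its Fourier transform at $|\kappa|=\lambda\le1$ gives
$$E(t)\lesssim\lambda^d+\lambda^{-2}[\eta_t]^2+\text{negligible}.$$
Insert (\ref{diss}) and apply (\ref{rec}) with $\lambda^{-2}=t_1R^{-C}$ and $C$ large. This gives $E(t_1)\preceq t_1^{-d/2}$; if $\lambda>1$ that bound is trivial. Integrating (\ref{diss}) bounds the second term.

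(b) Let $\theta_0=1$. For $l\ge1$ let $\theta_l$ be a smooth function of $w_z/\ell$ which vanishes for $w_z\le\ell/2$ and equals $1$ for $w_z\ge\ell$. We choose these so that $\theta_{l-1}=1$ near the support of $\theta_l$. Put $\xi^l=\theta_l\eta$ and
$$U_l=\sup_t\|\xi^l_t\|^2+\int\|N_R^{1/2}\xi^l_t\|^2dt+\int[\xi^l_t]^2dt,$$
where $t$ runs over $[0,2t_1-3Rl]$. Then $U_0\preceq1$. If $l\ge1$ and $C_2\ge4$, then $\xi_t^l$ is negligible for $t\le3R$, by Proposition \ref{tame}(a) with $r=w_z$. Up to negligible terms,
$$\partial_t\|\xi^l\|^2=-2\|N_R^{1/2}\xi^l\|^2+\ip{\xi^{l-1}}{i[L,\theta_l^2]\,\xi^{l-1}} .$$
The Gibbs weight carries no current, because $\Theta\Omega=\Omega$. Hence
$$\ip{m\Omega}{i[L,\theta_l^2]\,m\Omega}=\int\rho_\beta\,\nabla\theta_l^2\cdot{\rm Im}(\bar m\nabla m).$$
Write $\xi^{l-1}=m\Omega+\zeta$, with $m$ its profile. In the terms that contain $\zeta$, let the commutator act on the other factor and use (\ref{reg}). We obtain
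$$|\ip{\xi^{l-1}}{[L,\theta_l^2]\xi^{l-1}}|\preceq\ell^{-1}\|\xi^{l-1}\|\,[\xi^{l-1}].$$
Also $\|[L,\theta_l]\eta\|\preceq\ell^{-1}\|\xi^{l-1}\|$. With Proposition \ref{window} this gives
$$U_l\preceq(t_1^{1/2}\ell^{-1}+t_1\ell^{-2})\,U_{l-1},$$
and the exponent hidden in $\preceq$ does not depend on $l$. For $C_2$ large, each step gains a factor $R^{-1}$. So $1_{w_z>\ell}\,\eta_t$ is negligible.

By Proposition \ref{iota}(b), the quantities $m_t(y)$, $\nabla m_t(y)$ and $\rho_t(\chi_y)$ are then negligible for $w_z(y)>2\ell$. By Proposition \ref{tame}(a) they are also $O((T^3/w_z(y))^k)$ for every $k$. Integration over $y$ proves (b).
\end{proof}

\subsection{The diffusion constant}

\begin{proposition}\label{gk}
There is a $j_1$ such that, with $e(f)=\|W\nabla f\|+\|\nabla^2f\|_{H^{j_1}}$, all symmetric $f,m\in H^\infty(\R^d)$ satisfy
\begin{align}
\ip{e^{itL}L\iota(f)}{L\iota(m)}&=\nu_n\,c(t)\,\ip{\nabla f}{\nabla m}+O\big(\av t^Ce(f)\|\nabla m\|_{H^1}\big),\label{gk1}\\
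\ip{e^{itL}iL\iota(f)}{\iota(m)}&=\nu_n\int_0^tc(t')dt'\ \ip{\Delta f}m+O\big(\av t^Ce(f)\|\nabla m\|_{H^1}\big).\label{gk2}
\end{align}
\end{proposition}

The proof is given in Section 7. Test (\ref{gk2}) with $m=\int b(y)\chi_y\,dy$, where $\|b\|_{L^2}=1$. We find that the profile of $\Gamma_-e^{itL}L\iota(f)$ has norm $O(\av t^Ce(f))$, up to a negligible term. By the time-reversed form of (\ref{relax}),
\begin{equation}
\|\Gamma_-e^{i\tau L}L\iota(f)\|\lesssim\tau^Ce(f)+\text{negligible},\qquad R^{C_0}\le\tau\le T .
\label{current}
\end{equation}

Apply this to the system with $n=1$ and $V=0$, where $W=0$. Take $f(x)=\ell^{-1/2}f_0(x/\ell)$, with $f_0\in C_0^\infty$, $\|\nabla f_0\|=1$ and $\ell=T^M$. Then $\|\nabla f\|=1$ and $e(f)\lesssim T^{-M}$. By (\ref{gk1}), (\ref{split}) and (\ref{current}), $c(T)=O(T^{C-M})$, with $C$ independent of $M$. So $c$ decays rapidly.

Letting $\ell\to\infty$ at fixed $t$ in (\ref{gk1}) shows that $c$ is of positive type. It is real, because $iL\iota(f)$ is $J$-invariant for real $f$. Hence $0\le D<\infty$.

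\subsection{The heat equation and the proof of Theorem \ref{llt}}

Let again $\psi=\iota(A)$, with $A\ge0$ localized at $z$. Let $h_t^z$ be the symmetrized heat kernel, defined by
$$\widehat{h_t^z}(\kappa)=e^{-D|\kappa|^2t}\,\frac1{n!}\sum_\pi e^{-i\kappa\cdot\pi z}.$$
Fix the parameters
$$\tau=R^{C_0},\qquad\ell=T^{1/2}R^{C_2},\qquad\kappa_0=T^{-1/2}R^{C_3},\qquad t_0=TR^{-C_4},$$
where $C_3=C_1+1$ and $C_4$ is chosen below. Let $\theta$ be a smooth function of $w_z/\ell$ which equals $1$ for $w_z\le3\ell$ and vanishes for $w_z\ge4\ell$. For $|\kappa|\le\kappa_0$ let $f$ be $\theta$ times the symmetrization of $e^{i\kappa\cdot X}$. The mean of $W^2$ over any ball of radius $\ell$ is $O(\ell^{-2\mu})$. Therefore
\begin{equation}
\|f\|\preceq T^{d/4},\qquad\|\nabla f\|_{H^1}+\|Wf\|\preceq T^{d/4-\mu/2},\qquad e(f)\preceq T^{d/4-1/2-\mu/2}.
\label{fb}
\end{equation}
By Proposition \ref{nash}(a),
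\begin{equation}
\sup_{t_0\le t\le T}\|\eta_t\|\preceq T^{-d/4},\qquad\int_{t_0}^T[\eta_t]\,dt\preceq T^{1/2-d/4}.
\label{eb}
\end{equation}

Consider $y(t)=\ip{\iota(f)}{\psi_{t+\tau}}$ for $t_0\le t\le2T/3$, and put $\xi=e^{i\tau L}iL\iota(f)$. By (\ref{split}), $y'(t)=\ip{\Gamma_-\xi}{\eta_t}$ up to a negligible term. Proposition \ref{iota}(c) shows that $\|\eta_t-\iota(m_t)\|\lesssim[\eta_t]$ and that $(1-\Gamma_-)\iota(m_t)$ is negligible. So (\ref{current}) and (\ref{gk2}) give
$$|y'(t)-\nu_nD\ip{\Delta f}{m_t}|\preceq e(f)\,[\eta_t].$$
By Proposition \ref{nash}(b) we may replace $\Delta f$ by $-|\kappa|^2f$ here.

Next, $|\partial_t\ip{\iota(f)}{\psi_t}|\preceq\|\nabla f\|_{H^1}\|\eta_t\|$. Together with Propositions \ref{iota}(c) and \ref{omega}(c), this yields
\begin{equation}
|y(t)-\nu_n\ip f{m_t}|\preceq T^{-\mu/2}+T^{d/4}[\eta_t].
\label{ym}
\end{equation}
In view of (\ref{fb}) and (\ref{eb}), we arrive at
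$$\int_{t_0}^{2T/3}\big|y'+D|\kappa|^2y\big|\,dt\preceq T^{-\mu/2}.$$
The initial value is $y(t_0)=\rho_{t_0+\tau}(\bar f)$. By Proposition \ref{nash}(b) with $t_1=2t_0$, it differs from $Z(A)\widehat{h^z_{t_0}}(\kappa)$ by $O(\kappa_0t_0^{1/2}R^{C_2}+\kappa_0^2t_0)$. We choose $C_4$ so that this is $O(R^{-dC_3-1})$.

Call $t\in[T/3,2T/3]$ {\it good} if $[\eta_t]^2\le CR^{C_1}T^{-d/2-1}$. For $C$ large, the good times fill more than half of this interval. Now choose $\gamma$ so small that all terms $\preceq T^{-\mu/2}$ above are $O(R^{-dC_3-1})$. Solving the equation for $y$ and using (\ref{ym}), we obtain for good $t$
\begin{equation}
\big|\nu_n\widehat{\theta m_t}(\kappa)-Z(A)\widehat{h^z_t}(\kappa)\big|\lesssim R^{-dC_3-1},\qquad|\kappa|\le\kappa_0 .
\label{fourier}
\end{equation}

Suppose that $D=0$, and take $z=0$, $A=\chi_0$. Then (\ref{fourier}) implies $\|m_t\|^2\gtrsim\kappa_0^d=T^{-d/2}R^{dC_3}$. This contradicts Proposition \ref{nash}(a). Hence $D>0$.

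The modes $|\kappa|>\kappa_0$ of $h_t^z$ are then negligible. At good times, those of $\theta m_t$ have norm $\lesssim\kappa_0^{-1}\|\nabla(\theta m_t)\|\lesssim T^{-d/4}R^{-1}$. By Plancherel's theorem, and after decreasing $\gamma$ if necessary,
\begin{equation}
\big\|\eta_t-\nu_n^{-1}Z(A)\,h_t^z\,\Omega\big\|\lesssim T^{-d/4}R^{-1}\qquad\text{for good }t .
\label{L2}
\end{equation}

Let $A'\ge0$ be localized at $0$. Choose $t$ which is good for the forward evolution of $\iota(A')$, and such that $T-t$ is good for the backward evolution of $\iota(A)$. By (\ref{split}) and (\ref{L2}),
$$\ip{\iota(A)}{e^{-iTL}\iota(A')}=\nu_n^{-2}Z(A)Z(A')\int\rho_\beta\,h^z_{T-t}\,h^0_t+O(T^{-d/2}R^{-1}).$$
Since $\rho_\beta=\nu_n+O(W)$ and $\int Wh_t^0\lesssim T^{-\mu/2}$, this becomes
\begin{equation}
\ip{\iota(A)}{e^{-iTL}\iota(A')}=\nu_n^{-1}Z(A)Z(A')\,h_T^0(z)+O(T^{-d/2-\gamma}).
\label{final}
\end{equation}
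Take $A'=Q^*Q$, so that $Z(A')=1$, and use (\ref{corr}). This proves Theorem \ref{llt}. \qed

\subsection{Proofs of Theorems \ref{sahathm} and \ref{diff}}

We may use Proposition \ref{nash}(b) with $\gamma$ as small as we wish. Hence in a local state, for every $\varepsilon'>0$, the region $|X|>t^{1/2+\varepsilon'}$ contributes less than any power of $t$ to each moment of $X$.

\begin{proof}[Proof of Theorem \ref{sahathm}]
By Proposition \ref{iota}(a), $\|K\|Z_k(K)\ge\|K\Omega\|^2>0$. The case $k=n$ is Theorem \ref{llt}, so let $k<n$. Take $0\le\chi\in C_0^\infty(\R^{3(n-k)})$ with $\int\chi=1$, and let $A_y$ be the symmetrization of $\binom nkK\otimes\chi(\cdot-y)$. It is localized at $(0,y)$ with uniform bounds, and $\int A_y\,dy=\sum K_{i_1\dots i_k}$. We have
$$Z_n(A_y)=\binom nk\frac1{n!}\sum_\pi{\rm sgn}(\pi)\,\ip{\Omega^0(X,\pi Y)}{(K\otimes\chi(\cdot-y))\,\Omega^0}.$$
By Proposition \ref{omega}(a), permutations that move one of the last $n-k$ electrons contribute $O(W(y))$. To the remaining terms we apply Proposition \ref{cluster} below. One cluster consists of the nucleus and the first $k$ electrons, and every other electron is a cluster by itself. This gives
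\begin{equation}
Z_n(A_y)=\frac{\nu^{n-k}}{(n-k)!}\,Z_k(K)+O(W(y)).
\label{fact}
\end{equation}
Now integrate Theorem \ref{llt} over $|y|\le2t^{1/2+\varepsilon'}$, with $3n\varepsilon'<\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diff}]
Apply Theorem \ref{llt} to $\chi_z$, for which $Z(\chi_z)=\nu_n+O(W(z))$. Integrate over $|z|\le2t^{1/2+\varepsilon'}$ against $|z|^2$, or against $F(z/\sqrt t)$ with $F\in C_0^\infty$. This proves (b), and (a) for local states. Every normal state is a norm limit of convex combinations of local states, so (a) holds in general.

By (\ref{final}), the spectral measure of $\iota(A)$ has an integrable Fourier transform whenever $A\ge0$ is local. So $A\Omega=e^{\beta L/4}\iota(A)$ lies in the absolutely continuous subspace. These vectors span a dense subspace, which proves (c).
\end{proof}

\section{Some functional analysis}

\begin{proof}[Proof of Proposition \ref{tame}]
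(a) We may replace $r$ by a mollification of $1+r$, whose derivatives of positive order are bounded. By interpolation, $\|\psi\|_{j,r}$ is then equivalent to the sum of the norms
$$\|r^aP^\alpha(N+1)^{b/2}\psi\|,\qquad a+|\alpha|+b\le j .$$
Give such a monomial the grade $3a+2|\alpha|+b$, and commute it with $L$.
\begin{itemize}
\item The Laplacians replace a factor $r$ by $P$ or by a bounded function.
\item The potential $V$ removes factors $P$.
\item The field $\varphi(G)$ replaces factors $P$ by a single field operator, which is bounded by $(N+1)^{1/2}$, or it lowers $b$.
\end{itemize}
So the commutator is bounded by monomials of no larger degree and strictly smaller grade. Induction on the grade gives the first estimate. As usual, the computation is justified by first replacing the factors by bounded regularizations. An additional factor $(N+1)^{1/2}$ can only be kept or removed in this process, which gives the second estimate.

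(b) Let $\phi_y(X)$, $y\in\mathbb Z^d$, be a smooth periodic partition of unity with compact supports. Tameness with $r=\delta+w_y$ gives
$$\|\phi_{y'}B\phi_y\psi\|_j\lesssim w_y(y')^{-l}\|\phi_y\psi\|_{j+l}.$$
Take $l=|k|+d+1$ and apply Schur's test.
\end{proof}

\begin{proof}[Proof of Proposition \ref{omega}]
(a) By (A2), the functions $e^{-\tau u}g$, $0\le\tau\le\beta/2$, form a bounded set in Schwartz space. Write $b$ as the straight line from $X$ to $Y$ plus a Brownian bridge. Derivatives then fall on the Gaussian factor $e^{-|X-Y|^2/\beta}$, or on an integrand that is bounded with all its derivatives in each of the stated norms.

(b) The exponent in (\ref{FK}) is real and invariant under reversal of the path. The conjugation $J_f$ maps $e^{-\tau u}g_X$ to $e^{-(\beta/2-\tau)u}g_X$. Hence $\Theta\Omega^0=J\Omega^0=\Omega^0$.

Define $\Omega_\tau$ by (\ref{FK}) with paths of duration $\tau\le\beta/2$. Recall that
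$$a(f')e^{-a^*(f)}\Omega_f=-\ip{f'}f\,e^{-a^*(f)}\Omega_f .$$
We compute $\partial_\tau\Omega_\tau$ from the Markov property in two ways. Extending the path by $\epsilon$ at the end $X$ changes $f_b$ into $\epsilon g_X+e^{-\epsilon u}f_b$, and adds $\epsilon(\ip{g_X}{f_b}-V(X))$ to the exponent, to first order. Thus
$$-\partial_\tau\Omega_\tau=\big(H_p^X+\dG(u)+\varphi(g_X)\big)\Omega_\tau .$$
Extending it at the end $Y$ adds $\epsilon e^{-\tau u}g_Y$ to $f_b$, and adds
$$\epsilon\Big(\int_0^\tau\ip{g_{b_{\tau'}}}{e^{-(\tau-\tau')u}g_Y}\,d\tau'-V(Y)\Big)$$
to the exponent. At $\tau=\beta/2$ we have $e^{-\tau u}g_Y=\wt g_Y$, and the substitution $(q,u)\to(-q,-u)$ turns the integral into $\ip{\wt g_Y}{f_b}$. So at $\tau=\beta/2$ the same derivative equals $(H_p^Y+\varphi(\wt g_Y))\Omega^0$. Subtracting, we get $L\Omega^0=0$ pointwise. Applying $e^{itL}$ to $\Omega^0$ times a cutoff, and removing the cutoff by Proposition \ref{tame}(b), we obtain $e^{itL}\Omega^0=\Omega^0$.

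(c) The vacuum component of $\Omega^0(X,Y)$ is bounded below for $|X-Y|\le1$. By (a), the same is true of $\Omega(X,Y)$ if the points $x_j$ are far enough apart. A unit ball of such configurations lies within a fixed distance of every $z$. This proves the first claim. For the second, write $\rho_\beta(X)=\int\ip{\Omega^0(X,Y)}{\Omega(X,Y)}dY$. Permutations other than the identity contribute $O(W(X))$. The identity contributes $\nu_n+O(W(X))$, by the next proposition with all clusters being singletons.
\end{proof}

Give the nucleus the label $0$ and the position $z_0=0$, and let $\mathcal C$ be a partition of $\{0,\dots,n\}$. The {\it cluster system} is obtained by dropping from $V$ the terms that link different clusters, and by coupling each cluster to its own copy of the field. Its Liouvillian $L_{\mathcal C}$ is a sum over the clusters, and $\Omega^0_{\mathcal C}$ is a tensor product. The definitions of Section 3, Proposition \ref{tame} and Proposition \ref{omega}(a),(b) apply to it, with $S_n$ replaced by the group of permutations that preserve each cluster. The argument for (c) shows that $\Omega_{\mathcal C}\ne0$.

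Given $z\in\R^d$, divide $\R^3$ into cells, one for each cluster, by assigning every point to the nearest of $z_1,\dots,z_n$. Restriction to the cells, in the position variable dual to $q$, is an isometry $U:\mathfrak h\to\bigoplus_{\mathcal C}\mathfrak h$ that commutes with $u$ and $s$. By means of $\Gamma(U)$ we regard our system as acting on the Hilbert space of the cluster system, with form factor $Ug_X$. This embedding intertwines the operators $L$ and $\DD$.

\begin{proposition}\label{cluster}
Let $\epsilon$ be the maximum of $\av{z_i-z_j}^{-\mu}$ over $i,j$ in different clusters. Then $\Omega^0-\Omega^0_{\mathcal C}$ obeys the bounds of Proposition \ref{omega}(a) with an extra factor $\epsilon\av{X-z}$. For all $j$ and $k\in\mathbb Z$ there are $j'$ and $C$ such that
$$\|\av{X-z}^k(e^{itL}-e^{itL_{\mathcal C}})\psi\|_{j,|X-Y|}\lesssim\epsilon\,\av t^C\|\av{X-z}^{k+1}\psi\|_{j',|X-Y|}.$$
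\end{proposition}

\begin{proof}
By (A1) and Peetre's inequality, the two potentials differ by $O(\epsilon\av{X-z})$, and so do their derivatives. The same holds for the two form factors. Indeed, $g_x$ decays rapidly away from $x$ in position space, and the cell of $z_j$ contains a ball around $z_j$ whose radius is half the distance to the other clusters. Insert these bounds in (\ref{FK}), and in Duhamel's formula, using Proposition \ref{tame}(b) for the trivial group.
\end{proof}

\section{Proof of the Poincar\'e inequality}

There are three steps. We show that $\DD$ controls large momenta and large $\delta$. We then identify its kernel in $\sT$. A compactness argument combines the two.

\subsection{Coercivity}

\begin{proposition}\label{coercive}
Let $r=\min(\delta,\varrho)$ with $1\le\varrho\le\infty$, and suppose that all norms $\|\psi\|_{j,r}$ are finite. Then, uniformly in $\varrho$,
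$$\|\psi\|_{j,r}\le C_j\big(\|\DD\psi\|_{j+3,r}+\|\psi\|\big).$$
\end{proposition}

\begin{proof}
Since $\DD-(a,0)$ is tame,
\begin{equation}
\|(N+1)^{1/2}\psi\|_{j,r}\lesssim\|\DD\psi\|_{j,r}+\|\psi\|_{j,r}.
\label{Nb}
\end{equation}
Write $P_X=(p_i)$ and $P_Y=(p_i')$. Let $\mathcal G$ be the short-time Fourier transform in $(X,Y)$ with a Gaussian window. It maps isometrically into functions of $(X,Y,P)$, and
$$\|\psi\|_{j,r}\asymp\|(1+r+|P|+N^{1/2})^j\mathcal G\psi\| .$$
The weighted norm computed with any other window is bounded by this one times a Schwartz seminorm of that window [Gr, Chapter 11].

{\it The symbol of $S$.} Let $|q|\le1$. The operator $e^{-iq\cdot(x_i+tp_i)}$ shifts $x_i$ by $|tq|$. So its commutator with $V+\varphi(G)$ is of order $|tq|(N+1)^{1/2}$. By Duhamel's formula and Proposition \ref{tame}(a),
$$\big\|\big(\sigma_t(e^{-iq\cdot x_i})-e^{-iq\cdot(x_i+tp_i)}\big)\psi\big\|_{j,r}\lesssim|q|\av t^C\|(N+1)^{1/2}\psi\|_{j,r}.$$
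Under $\mathcal G$, the operator $e^{-iq\cdot(x_i+tp_i)}$ becomes multiplication by the same function, up to a change of the window of size $O(|q|\av t^C)$. The same statements hold for $y_i-tp_i'$. Now insert them in the component $S(s,q)$ of $S(s)$ at momentum $q$, and integrate over $t$. For $|s|\le1$ we obtain
\begin{equation}
\big\|(1+r+|P|)^j\big(\mathcal GS(s,q)\psi-\sqrt{2\pi}\,b\,\mathcal G\psi\big)\big\|\lesssim|q|\,\|(N+1)^{1/2}\psi\|_{j,r},
\label{symb}
\end{equation}
where
$$b(s,q;X,Y,P)=\sum_i\Big(g(0,q\cdot p_i)\,e^{-iq\cdot(x_i-sp_i)}-g(0,q\cdot p'_i)\,e^{-iq\cdot(y_i+sp'_i)}\Big).$$

{\it Ellipticity.} We claim that $\int_{|q|,|s|\le1}|b|^2dq\,ds$ has a positive lower bound on the set where $|P|\le2$ and $|P|+\delta\ge1$. Suppose that it tends to zero along a sequence. We may assume that $P$ converges, and that the $2n$ points $x_i,y_i$ fall into groups, with convergent differences within a group and divergent distances between groups. By the Riemann--Lebesgue lemma, the limiting contribution of each group to $b$ vanishes identically.

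Fix a group and measure positions from one of its points. Separating the frequencies in $s$ and using (A2), we find for every $p\in\R^3$ and all $q$
$$\sum_{i:\,p_i=p}e^{-iq\cdot x_i}=e^{-\beta q\cdot p/2}\sum_{i:\,p_i'=-p}e^{-iq\cdot y_i},$$
where the sums run over the group. Exponentials with distinct complex exponents are linearly independent. So both sums are empty if $p\ne0$, and for $p=0$ the $x_i$ are a permutation of the $y_i$. Thus $|P|+\delta\to0$, a contradiction.

{\it Conclusion.} The function $b$ is invariant under $(q,X,Y,P)\to(q/\lambda,\lambda X,\lambda Y,\lambda P)$. Let $1_\lambda$ be the indicator function of $\lambda\le|P|+r<2\lambda$, where $\lambda\ge1$. By ellipticity and (\ref{symb}),
$$\|1_\lambda\mathcal G\psi\|^2\lesssim\lambda^3\!\!\int\limits_{|q|\le1/\lambda,\,|s|\le1}\!\!\|1_\lambda b\,\mathcal G\psi\|^2\lesssim\lambda^{-2j-3}\|\DD\psi\|^2_{j+3,r}+\lambda^{-2j-2}\|(N+1)^{1/2}\psi\|_{j,r}^2 .$$
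Multiply by $\lambda^{2j+1}$, sum over dyadic $\lambda$, and use (\ref{Nb}). This gives
$$\|\psi\|_{j+1/2,r}\lesssim\|\DD\psi\|_{j+3,r}+\|\psi\|_{j,r}.$$
The last term is absorbed by means of $\|\psi\|_{j,r}\le\epsilon\|\psi\|_{j+1/2,r}+C_\epsilon\|\psi\|$.
\end{proof}

\subsection{The kernel of $\DD$}

\begin{proposition}\label{unique}
Consider the original system or any cluster system. If $\psi\in\sT$ is antisymmetric in $X$ and in $Y$ within each cluster, and $\DD\psi=0$, then $\psi$ is a multiple of $\Omega$.
\end{proposition}

\begin{proof}
{\it Step 1: the KMS relation.} Let $h$ denote functions whose Fourier transforms lie in $C_0^\infty(\R)$, and put $A(h)=\int h(t)\sigma_t(A)dt$. This operator is entire for $\sigma_t$. Let $\mathfrak R$ be the set of all $A\in\mm$ such that $A$ and $A^*$ are tame and
\begin{equation}
A(h)\psi=\sigma_{-i\beta/2}(\wt A(h))\psi\qquad\text{for all }h .
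\label{kms}
\end{equation}
It is a linear space, invariant under $\sigma_t$. Let $\hat f\in C_0^\infty(\R^3)$. Since $g>0$, we may integrate the equation $S\psi=0$ against $\hat f(q)\hat h(u)/g(q,u)$, in the copy of $\mathfrak h$ that belongs to a cluster $C$. The result is (\ref{kms}) for $A_f=\sum_{j\in C}f(x_j)$.

The space $\mathfrak R$ is an algebra. To see this, let $B_i=A_i(h_i)$ with $A_i\in\mathfrak R$. Since $\mm$ and $\mm'$ commute,
$$B_1B_2\psi=\sigma_{-i\beta/2}(\wt B_2)B_1\psi=\sigma_{-i\beta/2}(\wt{B_1B_2})\psi .$$
The same holds for $\sigma_t(B_1B_2)$, so $B_1B_2\in\mathfrak R$. Now let $h_1,h_2$ tend to the Dirac distribution by scaling, keeping $h$ in (\ref{kms}) fixed. The operators $B_i$ and $\wt B_i$ converge strongly on $\sT$, with uniform tame bounds. Hence $A_1A_2\in\mathfrak R$.

Let $\mathfrak B$ be the $*$-algebra generated by all $A(h)$, where $A$ is a product of operators $\sigma_t(A_f)$. It is invariant under complex time translations, and
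\begin{equation}
B\psi=\sigma_{-i\beta/2}(\wt B)\psi,\qquad B\in\mathfrak B .
\label{kms2}
\end{equation}
Choose $f>0$ with $\hat f\in C_0^\infty$. By Newton's identities, $\phi=\prod_jf(x_j)$ is a polynomial in the operators $A_{f^k}$. Let $\mathfrak B_0$ be the ideal of $\mathfrak B$ generated by the $\phi(h)$. Its elements map $\sT$ into $\sS$.

{\it Step 2: $\mathfrak B''=\mm$.} The algebra $\mathfrak N=\mathfrak B''\subset\mm$ is generated by the $\sigma_t(A_f)$. Let $F$ be a bounded operator commuting with it. The functions $A_f$ separate configurations up to permutations, so $F$ is multiplication by an operator-valued function $F(X)$, invariant under the permutations within clusters.

Differentiate $[F,\sigma_t(A_f)]=0$ at $t=0$, between smooth vectors with compact support, finitely many quanta and bounded frequencies. The first derivative gives
$$\sum_{j\in C}\nabla f(x_j)\cdot\nabla_jF(X)=0$$
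in the sense of distributions. These vector fields span $\R^d$ on the connected set where the $x_j$ are distinct. So $F(X)$ is constant, that is, $F$ commutes with all operators of the electrons.

The second derivative of $\sigma_t(A_f)$ is an operator of the electrons minus $\sum_{j\in C}\nabla f(x_j)\cdot\varphi(\nabla g_{x_j})$. Hence $F$ commutes with $\varphi(\nabla g_x)$ for all $x$, in each copy of the field. Thus $\varphi(g_x-g_y)$ is affiliated with $\mathfrak N$. Averaging $y$ over a large ball shows that $\varphi(g_x)$ is affiliated with $\mathfrak N$ as well. Finally, by (\ref{pull}), $\sigma_t(\varphi(g_x))-\varphi(e^{itu}g_x)$ is a time integral of evolved bounded functions of $X$, and these lie in $\mathfrak N$. So $\mathfrak N=\mm$.

{\it Step 3: uniqueness.} Relation (\ref{kms2}) holds for $\Omega$, and it is preserved by $J$. It therefore suffices to show that two $J$-invariant solutions $\psi_1,\psi_2\in\sT$ of (\ref{kms2}) are linearly dependent. For $B\in\mathfrak B_0$,
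$$\ip{\psi_1}{B\psi_2}=\ip{\sigma_{i\beta/2}(JBJ)\psi_1}{\psi_2}=\ip{\psi_2}{\sigma_{-i\beta/2}(B)\psi_1}.$$
Applying this twice, we see that the entire function $\zeta\mapsto\ip{\psi_2}{\sigma_\zeta(B)\psi_1}$ has period $i\beta$. It is polynomially bounded on horizontal strips, so it is constant. Hence
\begin{equation}
\ip{\psi_1}{B\psi_2}=\ip{\psi_2}{B\psi_1}.
\label{sym}
\end{equation}
Let $\mathcal K\subset\h\oplus\h$ be the closure of $\{(B\psi_1,B\psi_2):B\in\mathfrak B_0\}$. It is invariant under $\mathfrak B$, and by (\ref{kms2}) also under $J\mathfrak BJ$. By Step 2, and because $\mm$ is a factor, these two algebras generate $\mathcal B(\h)$. So $\mathcal K=\h\otimes E$ for a subspace $E\subset\mathbb C^2$.

By (\ref{sym}), the form $\ip{\xi_1}{\xi_2'}-\ip{\xi_2}{\xi_1'}$ vanishes on $\mathcal K\times\mathcal K$. Thus $E\ne\mathbb C^2$, and some non-trivial combination of $\psi_1,\psi_2$ is annihilated by $\mathfrak B_0$. It is then annihilated by $\phi>0$, so it vanishes.
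\end{proof}

The invariance argument of Step 3 also shows that $\mathfrak B_0\Omega$ is dense in $\h$.

\subsection{Compactness}

For $\psi\in\sT$ put $O_z(\psi)=\min_{c\in\mathbb C}\|w_z^{-k_0-1}(\psi-c\Omega)\|$.

\begin{proposition}\label{compact}
For every sequence $\epsilon_j>0$ there is an $l$ such that, for all $z$ and all antisymmetric $\psi\in\sT$,
$$O_z(\psi)\le l\,\|w_z^{-k_0}\DD\psi\|+\sum_{j\le l}\epsilon_j\|w_z^{-k_0}\psi\|_j .$$
\end{proposition}

\begin{proof}
Otherwise there are $z^l$ and $\psi_l$ such that, with $w=w_{z^l}$,
\begin{equation}
O_{z^l}(\psi_l)=1,\qquad\|w^{-k_0}\DD\psi_l\|\le1/l,\qquad\|w^{-k_0}\psi_l\|_j\le1/\epsilon_j\quad(j\le l).
\label{contra}
\end{equation}
Pass to a subsequence along which each difference $z^l_i-z^l_j$, $0\le i,j\le n$, either converges or tends to infinity. This defines a partition $\mathcal C$. Embed the system into the cluster system as in Section 5. Then translate each cluster that does not contain the nucleus, together with its copy of the field, so that $z^l$ converges. The potentials and form factors now converge locally to those of the cluster system. By Proposition \ref{cluster}, $\Omega$ converges locally to a non-zero multiple of $\Omega_{\mathcal C}$.

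Let $1_\ell$ be the indicator function of $|X|+|Y|\le\ell$ in the new coordinates. We show that $\{1_\ell\psi_l\}$ is precompact. The moments of $P$ and $N$ are locally bounded, by (\ref{contra}). It therefore suffices to find, for every $\epsilon>0$, a projection $\Pi$ of finite rank on the one-boson space with
$$\limsup_l\|(1-\Pi)1_\ell\,a\psi_l\|\le\epsilon .$$
By (\ref{contra}), $1_\ell a\psi_l$ is, up to $o(1)$, the sum of the two integrals
$$i\int_0^{\pm\infty}1_\ell\,e^{itL}\,1_{\pm s>0}G(s+t)\,e^{-itL}\psi_l\,dt .$$
By Proposition \ref{tame}(b), we make an arbitrarily small error, uniformly for large $l$, if we restrict to $|t|\le t'$ and multiply $G$ by a smooth cutoff to $w+\delta\le\ell'$, with $t'$ and $\ell'$ large. The one-boson vectors $1_{\pm s>0}e^{itu}G$ that then occur form a precompact set, because $G$ is permutation invariant and the form factors converge locally. This provides $\Pi$.

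So a subsequence of $\psi_l$ converges locally in norm to some $\psi$. By (\ref{contra}) and Fatou's lemma, $\psi$ lies in the space $\sT$ of the cluster system. It is antisymmetric within clusters. Let $\xi\in\sS$ be compactly supported in $X,Y$ and tensored with a test function of $s$ and $q$. By Proposition \ref{cluster}, $\DD^*\xi\to\DD_{\mathcal C}^*\xi$ in every polynomially weighted $L^2$ norm. Hence $\DD_{\mathcal C}\psi=0$.

By Proposition \ref{unique} there is a constant $c$ such that $1_\ell(\psi_l-c\Omega)\to0$ for every $\ell$. By antisymmetry, $\psi_l-c\Omega\to0$ on each set $w+\delta\le\ell$. The complement of this set contributes $O(1/\ell)$ to $\|w^{-k_0-1}(\psi_l-c\Omega)\|$, by (\ref{contra}). Thus $O_{z^l}(\psi_l)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poincare}]
Write $m=m_\psi$, $\zeta=\psi-m\Omega$ and $O^2=\int O_z(\psi)^2dz$. Note that $O\lesssim\|\psi\|<\infty$. Let $c_z$ be the minimizing constant in $O_z(\psi)$. The profile of $\psi-c_z\Omega$ is $m-c_z$. By Proposition \ref{iota}(b), this function and each of its derivatives is $\lesssim O_z(\psi)$ on the unit ball around $z$. Integrating over $z$ gives
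\begin{equation}
\|\zeta\|+\|\nabla m\|_{H^j}\lesssim O\qquad\text{for every }j .
\label{O}
\end{equation}
Since $\DD\Omega=0$, we have $\DD(m\Omega)=\DD((m-m(z))\Omega)$ for every $z$. So (\ref{cells}), Proposition \ref{tame}(b) and (\ref{O}) give $\|\DD(m\Omega)\|_j\lesssim O$. Proposition \ref{coercive} then yields $\|\zeta\|_j\lesssim\|\DD\psi\|_{j+3}+O$. Using (\ref{cells}) once more, we find constants $C_j$ with
$$\Big(\int\|w_z^{-k_0}(\psi-m(z)\Omega)\|_j^2\,dz\Big)^{1/2}\le C_j\big(\|\DD\psi\|_{j+3}+O\big).$$
Apply Proposition \ref{compact} to $\psi-m(z)\Omega$, with $\epsilon_j=2^{-j-2}/C_j$, and take the $L^2$ norm in $z$. The result is $O\le C\|\DD\psi\|_{l+3}+O/2$. With (\ref{O}), this proves the theorem.
\end{proof}

\section{Proofs of some propositions}

\begin{proof}[Proof of Proposition \ref{iota}]
(a) By (\ref{kms2}), $e^{-\beta L/2}B\Omega=\wt B\Omega=JB^*\Omega$ for $B\in\mathfrak B_0$. The space $\mathfrak B_0\Omega$ is dense, is invariant under $e^{-\beta L/2}$, and consists of vectors with compact spectral support. So it is a core for $e^{-\beta L/2}$. A local observable $A$ maps $\sT$ into $\sS$, and
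$$\ip{e^{-\beta L/2}B\Omega}{A\Omega}=\ip{JAJ\Omega}{B^*\Omega}=\ip{B\Omega}{\wt A\Omega}.$$
Hence $e^{-\beta L/2}A\Omega=\wt A\Omega$, which gives the formulas for $\iota(A)$.

If $A\Omega=0$, then $AB\Omega=\sigma_{-i\beta/2}(\wt B)A\Omega=0$ for all $B\in\mathfrak B_0$, so $A=0$. The span of the positive local observables contains all products of two local observables, and local observables are strongly dense in $\mm$. So the closed span in question contains $B\theta\Omega$ for every $B\in\mathfrak B_0$ and every symmetric $\theta\in C_0^\infty$. It therefore contains the dense set $\mathfrak B_0\Omega$.

(b), (c) Write (\ref{defiota}) as $\iota(A)=\int k(t)e^{itL}(A+\wt A)\Omega\,dt$. The kernel $k$ and its derivative decay exponentially, and $\int k=1/2$. For $L\iota(A)$, replace $k$ by $ik'$.

By Proposition \ref{omega}(a), the vectors $A\Omega$ and $\wt A\Omega$ satisfy the bounds in (b), and $f(X)\Omega$ and $f(Y)\Omega$ satisfy the first two bounds in (c). These bounds survive the integration, by Proposition \ref{tame} and (\ref{pull}). The last bound in (c) follows from $\|(f(X)-f(Y))\Omega\|\lesssim\|\nabla f\|$ and
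\begin{equation}
Lf(X)\Omega=-(\nabla f\cdot\nabla_X+\tfrac12\Delta f)\Omega,\qquad Lf(Y)\Omega=(\nabla f\cdot\nabla_Y+\tfrac12\Delta f)\Omega .
\label{Lf}
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition \ref{apriori}]
A vector of the second kind is a linear combination of polynomially many vectors $L\iota(A)$, with uniformly localized $A$ and polynomially bounded coefficients. So we may assume that $\psi=\iota(A)$ or $L\iota(A)$.

{\it Incoming quanta.} By (\ref{pull}),
$$\|a(s)\psi_t\|\le\|a(s-t)\psi\|+\|\psi\|\int_{-\infty}^s\|G(s')\|\,ds',\qquad t\ge0 .$$
The right side is negligible in $L^2(s<-R)$.

{\it Number of quanta.} Fix $t$ and let $M_{t'}=1+\dG(1_{s<2R-t+t'})$. This operator is conserved by the free evolution. Hence
$$\partial_{t'}\|M_{t'}^{j/2}\psi_{t'}\|\lesssim\sup_{X,Y}\|1_{s<2R-t+t'}G\|\ \|M_{t'}^{(j-1)/2}\psi_{t'}\| .$$
The integral of the supremum over $t'\le t$ is $O(R)$. By induction, $\|M_t^{j/2}\psi_t\|\lesssim R^j$. Since $\Gamma_+\le\exp(-\dG(1_{s\ge2R}))$, it follows that $\|(N+1)^{j/2}\eta_t\|\lesssim R^j$.

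{\it Momenta.} Let $\Pi_\varrho=1_{|P_X|>\varrho}\in\mm$. On the strip $0\le{\rm Re}\,\zeta\le\beta/2$ consider
$$F(\zeta)=e^{\zeta^2}\,\Pi_\varrho\,e^{-(\zeta+it)L}A\Omega .$$
This function is analytic and uniformly bounded, by Proposition \ref{iota}(a). On the line ${\rm Re}\,\zeta=\beta/2$, the vector to the right of $\Pi_\varrho$ is $\sigma_{-t'}(\wt A)\Omega$, where $t'=t+{\rm Im}\,\zeta$. Let $\theta$ be a smooth cutoff to $w_z\le\ell$. By Proposition \ref{tame}(a),
$$\|(1-\theta)\sigma_{-t'}(\wt A)\Omega\|\lesssim\av{t'}^3/\ell .$$
Since $\sigma_{-t'}(\wt A)\in\mm'$,
$$\|\Pi_\varrho\,\theta\,\sigma_{-t'}(\wt A)\Omega\|\le\|A\|\,\|\Pi_\varrho\theta\Omega\|\le C_k\ell^{d/2}\varrho^{-k}$$
for every $k$. Choosing for $\ell$ a high power of $\varrho$, we get $\|F\|\le C_kT^3\varrho^{-k}$ on this line, for every $k$. By the three lines theorem, bounds of the same form hold near $\zeta=\beta/4$. By Cauchy's formula they hold for $F'(\beta/4)$ too. Thus $\|\Pi_\varrho\psi_t\|\le C_kT^3\varrho^{-k}$.

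Exchanging the two edges of the strip gives the same estimate for $P_Y$. Hence $\|\av P^j\eta_t\|\le\|\av P^j\psi_t\|\lesssim T^3$ for every $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gk}]
Proposition \ref{iota}(a) extends by continuity to $f$ and $m$. Together with (\ref{Lf}), it shows that the left side of (\ref{gk1}) equals
$$-\big\langle e^{itL}(\nabla f(X)\cdot\nabla_X+\tfrac12\Delta f(X))\Omega^0,\ (\nabla m(Y)\cdot\nabla_Y+\tfrac12\Delta m(Y))\Omega\big\rangle .$$
We replaced the first $\Omega$ by $\Omega^0$, which is allowed because the second vector is antisymmetric. The second vector has norm $\lesssim\|\nabla m\|_{H^1}$.

The first vector differs from $\nabla f(Y)\cdot e^{itL}\nabla_X\Omega^0$ by $O(\av t^C\|\nabla^2f\|_{H^{j_1}})$. To see this, subtract the constant $\nabla f(z)$ from $\nabla f$ in both expressions. Then use Proposition \ref{tame}(b) and the estimates (\ref{cells}), for the trivial group and with $\nabla_X\Omega^0$ in place of $\Omega$. What remains is
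$$\int\overline{\nabla f(Y)}\cdot\big(c_t(Y)\nabla m(Y)+c_t'(Y)\Delta m(Y)\big)\,dY,$$
where the matrix $c_t$ and the vector $c_t'$ are
$$c_t(Y)=-\int\ip{e^{itL}\nabla_X\Omega^0}{\nabla_Y\Omega}_{\mathcal F}\,dX,\qquad c'_t(Y)=-\tfrac12\int\ip{e^{itL}\nabla_X\Omega^0}{\Omega}_{\mathcal F}\,dX .$$
By Proposition \ref{tame} and Sobolev's inequality, $e^{itL}\nabla_X\Omega^0$ decays rapidly in $|X-Y|$, pointwise. So the permutations in $\Omega$ other than the identity contribute $O(\av t^CW(Y))$.

With an error of the same size, Proposition \ref{cluster}, applied at $z=Y$, lets us replace the system by $n$ unbound electrons with independent fields. There the integrals factorize and do not depend on $Y$. By rotation invariance and (\ref{c}), $c_t'=0$ and $c_t$ is $\nu_nc(t)$ times the identity matrix. This proves (\ref{gk1}).

For real $f$ and $m$, the vectors $\iota(f)$ and $\iota(m)$ are invariant under $J$ and $\Theta$. So $\ip{e^{itL}\iota(f)}{\iota(m)}$ is real and even in $t$, and the left side of (\ref{gk2}) vanishes at $t=0$. By linearity it does so for complex $f,m$ as well. Integrating (\ref{gk1}) gives (\ref{gk2}).
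\end{proof}

\end{document}
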